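\documentclass{amsart}
\usepackage{amssymb}
\usepackage[a4paper,left=2.25cm,right=2.25cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\DW}{\ket{\mathrm{DW}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}

\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{rmk}{Remark}

\title[The leftmost particle of the XXZ domain wall]{Cauchy identities, six-vertex model partition functions and the leftmost particle of the XXZ domain wall}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{XXZ chain, domain wall, six-vertex model, Cauchy identity, Fredholm determinant}

\begin{document}

\begin{abstract}
We study the leftmost particle of the XXZ spin chain started from a domain wall. Its large-time law at anisotropy $\Delta\neq0$ was left open by Saenz, Tracy and Widom. Using the Yang--Baxter equation and a Cauchy identity for the six-vertex model, we write its distribution function as an alternating series that obeys Bonferroni inequalities. We deduce that the Tracy--Widom law of the free chain fails for every $\Delta\neq0$, and that the particle has a random limiting velocity. For $0<|\Delta|\leq1/\sqrt2$ we obtain the whole law of this velocity as a Fredholm determinant. For larger $|\Delta|$ we obtain the law above an explicit threshold. For all $\Delta\ne0$ we also find the probability that the particle reaches the edge of the light cone, which is of order $t^{-1/3}$.
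\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the XXZ chain with Hamiltonian
\begin{align*}
H=\frac12\sum_{j\in\mathbb Z}\left(\sigma^x_j\sigma^x_{j+1}+\sigma^y_j\sigma^y_{j+1}+\Delta(\sigma^z_j\sigma^z_{j+1}-1)\right),\qquad \Delta\in\mathbb R.
\end{align*}
At time zero each site $j\geq1$ holds a particle (an up spin) and each site $j\leq0$ is empty. We write $X(t)$ for the position of the leftmost particle at time $t$. At $\Delta=0$ the chain is free, and $-t^{-1/3}(X(t)+2t)$ converges to the GUE Tracy--Widom law \cite{er}. Saenz, Tracy and Widom \cite{stw} took up the corresponding problem for $\Delta\neq0$. They obtained a multiple integral formula for finitely many particles and proposed a conjectural series on the scale $t^{1/3}$, leaving the asymptotics open.

Hydrodynamics predicts that for $|\Delta|<1$ the magnetization front travels at speed $2\sqrt{1-\Delta^2}$, inside the light cone \cite{cdv}. The region ahead of such fronts has been studied numerically and heuristically \cite{ste2,bk}. A Tracy--Widom law has been derived in a limit of large anisotropy, from a different initial state \cite{fs}. To our knowledge, no limit law for $X(t)$ has been proved for any $\Delta\neq0$. We prove one here.

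Our method comes from the work of Wheeler and Zinn-Justin on refined Cauchy identities \cite{wzj}. They attach an auxiliary lattice of $R$ matrices to a partition function and move it by the Yang--Baxter equation until part of the lattice freezes. This turns an infinite Cauchy sum into a domain wall partition function. They also use the $F$ basis to turn lattices into sums over subsets. We apply both devices to a lattice with complex weights, and read the Cauchy identity backwards, so that a domain wall partition function becomes a sum of squares. There are four steps.

{\bf 1.} Cut a corner out of a domain wall lattice. Insert auxiliary lattices along the cut, and push them to the boundaries. Freezing then expands the partition function in terms of smaller ones whose corner is empty.

{\bf 2.} Expand the coefficients by the Cauchy identity. The expansion can now be inverted by telescoping, with an explicit remainder.

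{\bf 3.} Choose the rapidities so that the lattice is a unitary circuit followed by its inverse. Every term and every remainder becomes a sum of squares. This gives Bonferroni inequalities, which survive in the Hamiltonian limit.

{\bf 4.} Let $t\to\infty$ in each term separately, and evaluate the limit by Izergin's determinant.

The inequalities are what make the last step possible, since they remove any need for bounds that are uniform in the order of the term.

The paper has six sections. Section \ref{sec:model} sets up the models, and Section \ref{sec:corner} proves the corner expansion and the Cauchy identity. In Section \ref{sec:bonf} we show that
\begin{align}
\label{intro1}
\PP(X(t)>-m)=\sum_{k\geq0}(-1)^kT_k,\qquad
T_k=\sum_{\substack{n_1\geq\cdots\geq n_k\geq0\\ 0\leq\nu_1<\cdots<\nu_k}}
\left|\oint\phi_\nu(\xi_1,\dots,\xi_k)\prod_{i=1}^k\xi_i^{n_i+m}e^{\ii t\eps(\xi_i)}\frac{d\xi_i}{2\pi\ii}\right|^2,
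\end{align}
and that the partial sums are alternately upper and lower bounds. Here $\eps(\xi)=\xi+\xi^{-1}-2\Delta$, and $\phi_\nu$ is the Bethe wavefunction \eqref{phi}. Alternating expansions for frozen corners occur in the work of Colomo and Pronko \cite{cp1,cp2}, and \eqref{intro1} is similar in spirit to the quantum Gelfand--Levitan series \cite{ctw}. The link between this quench and domain wall lattices was used by St\'ephan \cite{ste1} to compute the return probability.

In Section \ref{sec:vel} we prove that for $\Delta\neq0$ and $v_{|\Delta|}<v\leq1$,
\begin{align}
\label{intro2}
\lim_{t\to\infty}\PP(X(t)>-2vt)=\det(1-K)_{L^2(W_v)},
\end{align}
where $K$ is an explicit rational kernel and $W_v$ is an arc of the unit circle. The threshold $v_{|\Delta|}$ is never larger than $\max(\sqrt{1-\Delta^2},1/\sqrt2)$.\footnote{For $|\Delta|>1$ this maximum is to be read as $1/\sqrt2$.} When $|\Delta|=\cos\gamma\leq1/\sqrt2$ this determines the limit completely: $-X(t)/2t$ converges in distribution to a random variable $V\in(\sin\gamma,1)$ with
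\begin{align}
\label{intro3}
\PP(V<v)=\det(1-\mathcal K)_{L^2(0,\ell)},\qquad
\mathcal K(\lambda,\lambda')=\frac{-\sin\gamma}{2\pi\sinh(\lambda'-\lambda+\ii\gamma)\sinh(\lambda'-\lambda+2\ii\gamma)},
\end{align}
where $\tanh\ell=\tan\gamma\,\sqrt{1-v^2}/v$. For $|\Delta|>1/\sqrt2$ we do not determine the law below $v_{|\Delta|}$.

In Section \ref{sec:edge} we treat the scaling considered in \cite{stw}, and prove that for every $\Delta\neq0$ and $a\in\mathbb R$,
\begin{align}
\label{intro4}
\lim_{t\to\infty}t^{1/3}\,\PP\big(X(t)\leq-2t-at^{1/3}\big)=\frac1{4\Delta^2}\int_a^\infty\mathrm{Ai}(y)^2\,dy.
\end{align}
This differs sharply from the six-vertex model with positive weights, where Tracy--Widom fluctuations of the frozen boundary have recently been proved \cite{li,liao,arc}. Two appendices contain the Hamiltonian limit and some facts about free evolution.

\section{Spin chain and six-vertex model}
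\label{sec:model}

\subsection{Definition of the spin chain}

Label an occupied site by $1$ and an empty site by $0$. Then $H=\sum_jh_{j,j+1}$, where $h$ annihilates $\ket{00}$ and $\ket{11}$, and
\begin{align*}
h\ket{01}=\ket{10}-\Delta\ket{01},\qquad h\ket{10}=\ket{01}-\Delta\ket{10}.
\end{align*}
The Hilbert space has an orthonormal basis of all configurations that can be reached from the domain wall $\DW$ by finitely many hops. The operator $H$ is essentially self-adjoint on their span (Appendix \ref{app:trotter}). If $\Pi_m$ is the projector onto configurations with no particle at sites $j\leq-m$, then
\begin{align*}
\PP(X(t)>-m)=\|\Pi_me^{-\ii tH}\DW\|^2.
\end{align*}
Conjugation by $(-1)^{\text{number of hops}}$ sends $H_\Delta$ to $-H_{-\Delta}$. Since $H$ is real, the law of $X(t)$ depends only on $|\Delta|$. From now on $\Delta\geq0$.

\subsection{$R$ matrix, Yang--Baxter and unitarity relations}

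For $\Delta\neq1$ let $[u]=\sinh u$ and $\Delta=\cosh\eta$, with $\eta>0$ or $\eta=\ii\gamma$, $0<\gamma\leq\pi/2$. For $\Delta=1$ let $[u]=u$ and $\eta=1$. Put
\begin{align*}
c=[\eta],\qquad \xi(u)=\frac{[u]}{[u+\eta]},\qquad\kappa(u)=\frac{c}{[u+\eta]},\qquad f(u)=\frac1{\xi(u)},\qquad S(\xi,\xi')=1+\xi\xi'-2\Delta\xi.
\end{align*}
Write $\xi,\kappa$ for the values at $u$, and $\xi',\kappa'$ for the values at $u'$. The addition formula gives
\begin{gather}
\label{id1}
\xi-\xi'=\frac{\kappa\kappa'}{c}[u-u'],\qquad S(\xi,\xi')=\frac{\kappa\kappa'}{c}[u'-u+\eta],\qquad \frac{d\xi}{du}=\frac{\kappa^2}{c}=\frac{\xi\,\eps(\xi)}{c},\\
\label{id2}
\xi(-u)=\frac{\xi}{2\Delta\xi-1},\qquad\kappa(-u)=\frac{\kappa}{1-2\Delta\xi},\qquad\xi(-u-\eta)=\frac1\xi,\qquad\kappa(-u-\eta)=-\frac\kappa\xi.
\end{gather}
The $R$ matrix, in braid form, is the operator $G(u)$ on $\mathbb C^2\otimes\mathbb C^2$ that fixes $\ket{00}$ and $\ket{11}$ and satisfies
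\begin{align*}
G(u)\ket{01}=\kappa(u)\ket{01}+\xi(u)\ket{10},\qquad G(u)\ket{10}=\kappa(u)\ket{10}+\xi(u)\ket{01}.
\end{align*}
With $G_i$ acting on tensor factors $i$ and $i+1$, it obeys
\begin{align*}
G_1(u)G_2(u+u')G_1(u')=G_2(u')G_1(u+u')G_2(u),\qquad G(u)G(-u)=1.
\end{align*}
We shall also use $G(u)=1+uh/c+O(u^2)$, and
\begin{align}
\label{conj}
\overline{\xi(u)}=\xi(-u),\qquad\overline{\kappa(u)}=\kappa(-u)\qquad\text{for }u\in\ii c\,\mathbb R.
\end{align}

\subsection{Domain wall partition functions}

Take an $N\times N$ lattice. Its rows carry rapidities $x_1,\dots,x_N$ from top to bottom, and its columns carry $y_1,\dots,y_N$ from left to right. Each edge is labelled $0$ or $1$. The vertex $(i,j)$ has the following weights, where $u=x_i+y_j$ and labels are listed in the order (left, top, right, bottom):
\begin{align*}
(0,0,0,0),\ (1,1,1,1):\ 1,\qquad (0,1,0,1),\ (1,0,1,0):\ \xi(u),\qquad (0,0,1,1),\ (1,1,0,0):\ \kappa(u).
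\end{align*}
Thus a vertex acts as $G(u)$ from its (left, bottom) edges to its (top, right) edges. The weights are invariant under transposition of the lattice.

Let $z(x;y)$ be the partition function with labels $0$ on the left and top boundaries and $1$ on the right and bottom boundaries. By the Yang--Baxter equation it is symmetric in $x$ and in $y$. It satisfies the recursion \cite{kor}
\begin{align}
\label{remove}
z(x,u;\,y,-u)=z(x;y).
\end{align}
Indeed, place row $u$ at the top and column $-u$ at the right. Since $\xi(0)=0$ and $\kappa(0)=1$, both lines freeze with weight $1$. Izergin's formula \cite{ize} reads
\begin{align}
\label{izergin}
z(x;y)=\frac{\prod_{i,j}[x_i+y_j]}{\prod_{i<j}[x_i-x_j][y_i-y_j]}\det_{1\leq i,j\leq N}\left(\frac{c}{[x_i+y_j][x_i+y_j+\eta]}\right).
\end{align}

Fix $s\leq N$, and call the top left $s\times s$ block the \emph{corner}. Let $F(x;y)$ be the part of $z(x;y)$ in which every edge of the corner has label $0$. For $I\subset\{1,\dots,s\}$ we write $I^c=\{1,\dots,s\}\setminus I$ and $x_I=(x_i)_{i\in I}$. We write $x\setminus I$ for $x$ with $x_I$ deleted. In $F(x\setminus I;y\setminus J)$, where $|I|=|J|=k$, the corner has size $s-k$.

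\subsection{Sorting of lattice lines}

The next lemma expresses the completeness of the $F$ basis of \cite{ms}; see also \cite[Appendix A]{wzj}. We include the short proof.

\begin{lem}
\label{lem:sort}
Let $C(x_1,\dots,x_s)\in(\mathbb C^2)^{\otimes s}$ be a vector and $D(x_1,\dots,x_s)$ a covector such that
\begin{align}
\label{exch}
C(\dots,x_{i+1},x_i,\dots)=G_i(x_i-x_{i+1})\,C(x),\qquad D(\dots,x_{i+1},x_i,\dots)\,G_i(x_i-x_{i+1})=D(x).
\end{align}
Then for generic $x$, with $k=|I|$,
\begin{align*}
D(x)C(x)=\sum_{I}\ \prod_{i\in I,\,l\in I^c}f(x_i-x_l)\ D(x_I,x_{I^c})\ket{1^k0^{s-k}}\ \bra{0^{s-k}1^k}C(x_{I^c},x_I).
\end{align*}
\end{lem}

\begin{proof}
For two orderings $\pi,\pi'$ of the lines, let $G_{\pi'\pi}$ be the product of $R$ matrices along a wiring diagram from $\pi$ to $\pi'$. By the Yang--Baxter and unitarity relations it does not depend on the diagram. With $\pi_0$ the original ordering, put
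\begin{align*}
r_I=G_{\pi_0,(I,I^c)}\ket{1^k0^{s-k}},\qquad l_I=\bra{0^{s-k}1^k}G_{(I^c,I),\pi_0}.
\end{align*}
These do not depend on the orderings inside $I$ and $I^c$, because $G$ fixes $\ket{00}$ and $\ket{11}$.

Clearly $l_Ir_{I'}=0$ if $|I|\neq|I'|$. If $|I|=|I'|$ and $I\neq I'$, choose a line in $I'\setminus I$ and place it first in both orderings. It crosses no other line, yet has label $1$ at one end and $0$ at the other. So again $l_Ir_{I'}=0$.

If $I=I'$, the labels $1$ must move a total of $k(s-k)$ steps through $k(s-k)$ crossings. The lattice therefore freezes, and $l_Ir_I=\prod_{i\in I,l\in I^c}\xi(x_i-x_l)$.

It follows that $\sum_Ir_Il_I/(l_Ir_I)$ is the identity. Insert it between $D$ and $C$, and absorb the auxiliary lattices using \eqref{exch}.
\end{proof}

\section{Corner expansion and Cauchy identity}
\label{sec:corner}

\subsection{Lattice formulation of the corner expansion}

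For $I,J\subset\{1,\dots,s\}$ define
\begin{align*}
\omega_x(I)=\prod_{i\in I}\Bigg(\prod_{l\in I^c}f(x_i-x_l)\prod_{l>s}\xi(x_i+y_l)\Bigg),\qquad
\omega_y(J)=\prod_{j\in J}\Bigg(\prod_{l\in J^c}f(y_j-y_l)\prod_{l>s}\xi(x_l+y_j)\Bigg).
\end{align*}

\begin{thm}
\label{thm:corner}
The domain wall partition function has the expansion
\begin{align}
\label{corner}
z(x;y)=\sum_{|I|=|J|}z(x_I;y_J)\,\omega_x(I)\,\omega_y(J)\,F(x\setminus I;y\setminus J).
\end{align}
\end{thm}

\begin{proof}
Cut the lattice along the right and bottom sides of the corner. The corner gives a vector $C$ and the remaining L-shaped region gives a covector $D$. Both are indexed by the labels of $s$ horizontal and $s$ vertical edges.

The Yang--Baxter equation moves an $R$ matrix along two adjacent rows, and the boundary labels $00$ and $11$ absorb it. So \eqref{exch} holds for the horizontal edges with respect to $x_1,\dots,x_s$. By transposition it holds for the vertical edges with respect to $y_1,\dots,y_s$. Apply Lemma \ref{lem:sort} to both sets of edges. This gives a sum over $I$ and $J$, with the factors $f$ of $\omega_x(I)\omega_y(J)$. Conservation of labels in the corner forces $|I|=|J|$.

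In the sorted corner, the rows $I^c$ lie on top and have label $0$ at both ends. A row with zeros above it cannot return from label $1$ to label $0$. These rows therefore freeze, one after another, with weight $1$. The same holds for the columns $J^c$. What remains of the corner is $z(x_I;y_J)$.

In the sorted L-shaped region, the rows $I$ lie on top and enter with label $1$. They freeze into vertices $(1,0,1,0)$, and the columns $J$ freeze into vertices $(0,1,0,1)$. What remains is an L-shaped region with zeros along its cut. Hence the sorted L-shaped region has partition function
\begin{align}
\label{Q}
Q(I,J)=\prod_{i\in I,\,l>s}\xi(x_i+y_l)\prod_{j\in J,\,l>s}\xi(x_l+y_j)\ F(x\setminus I;y\setminus J),
\end{align}
and \eqref{corner} follows.
\end{proof}

\subsection{Specialization to a Cauchy identity}

For any sequence $n=(n_1,\dots,n_k)$ of non-negative integers, ordered or not, let
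\begin{align*}
E_n(u_1,\dots,u_k)=\sum_{\sigma\in S_k}\prod_{i=1}^k\kappa(u_{\sigma(i)})\,\xi(u_{\sigma(i)})^{n_i}\prod_{i<j}f(u_{\sigma(j)}-u_{\sigma(i)}).
\end{align*}
This is symmetric, and regular at $u_i=u_j$. If $n'$ has length $k'$, then the concatenation $nn'$ satisfies
\begin{align}
\label{concat}
E_{nn'}(u)=\sum_{|I|=k'}E_n(u\setminus I)\,E_{n'}(u_I)\prod_{i\in I,\,l\notin I}f(u_i-u_l).
\end{align}

The following identity is equivalent to one of Cantini, Colomo and Pronko \cite{ccp}. It is a spin-$\frac12$ counterpart of the Cauchy identity of \cite[Section 4]{wzj}; see also \cite{pet}. Here it comes directly from Theorem \ref{thm:corner}.

\begin{cor}
\label{cor:cauchy}
If $|\xi(u_i)|<1$ and $|\xi(v_i)|<1$ for all $i$, then
\begin{align}
\label{cauchy}
z(u_1,\dots,u_k;v_1,\dots,v_k)=\sum_{0\leq n_1<\cdots<n_k}E_n(u)E_n(v).
\end{align}
\end{cor}

\begin{proof}
By \eqref{remove}, $z(u;v)=z(u,0;v,0)$. Expand the right side by \eqref{corner} with $s=k$. A lattice of size $r+1$ can have an empty corner of size $r$ only if $r\leq1$. The corresponding values are $F(0;0)=1$ and $F(u_i,0;v_j,0)=\kappa(u_i)\kappa(v_j)$. Therefore
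\begin{align*}
\Big(1-\prod_{l}\xi(u_l)\xi(v_l)\Big)z(u;v)=\sum_{i,j}\kappa(u_i)\kappa(v_j)\prod_{l\neq i}\xi(u_l)f(u_l-u_i)\prod_{l\neq j}\xi(v_l)f(v_l-v_j)\ z(u\setminus i;v\setminus j).
\end{align*}
The right side of \eqref{cauchy} obeys the same recursion, as one sees by separating the terms with $n_1=0$ from those with $n_1\geq1$. Induction on $k$ completes the proof.
\end{proof}

\section{Bonferroni inequalities for the leftmost particle}
\label{sec:bonf}

\subsection{Inversion of the corner expansion}

Assume that the rapidities are small, so that all sums below converge absolutely. For a set $\mathcal N$ of finite sequences, put
\begin{align*}
\langle\mathcal N\rangle=\sum_{n\in\mathcal N}\ \sum_{|I|=|J|=\text{length}(n)}E_n(x_I)E_n(y_J)\,\omega_x(I)\omega_y(J)\,F(x\setminus I;y\setminus J).
\end{align*}
For $k\geq1$, let $\mathcal N_k$ consist of all sequences of the form $n_1<\cdots<n_r\geq n_{r+1}\geq\cdots\geq n_{r+k-1}$ with $r\geq1$. Set $R_0=F(x;y)$ and $R_k=\langle\mathcal N_k\rangle$. Finally, define
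\begin{align}
\label{TN}
T_k^{N}=\sum_{n_1\geq\cdots\geq n_k\geq0}\ \sum_{|I|=|J|=k}E_n(x_I)E_n(y_J)\,\omega_x(I)\omega_y(J)\,z(x\setminus I;y\setminus J).
\end{align}

\begin{lem}
\label{lem:tele}
For all $k\geq0$ we have $T_k^N=R_k+R_{k+1}$. Consequently, for all $K\geq0$,
\begin{align}
\label{tele}
F(x;y)=\sum_{k<K}(-1)^kT_k^N+(-1)^KR_K.
\end{align}
\end{lem}

\begin{proof}
Expand $z(x\setminus I;y\setminus J)$ in \eqref{TN} by \eqref{corner}, as a sum over $I'$ and $J'$. Then expand $z(x_{I'};y_{J'})$ by \eqref{cauchy}. We have
\begin{align*}
\omega_x(I)\,\omega_{x\setminus I}(I')=\omega_x(I\cup I')\prod_{i\in I,\,l\in I'}f(x_i-x_l),
\end{align*}
and likewise for $y$. So \eqref{concat} gives $T_k^N=\langle\mathcal M_k\rangle$, where $\mathcal M_k$ consists of a strictly increasing sequence (possibly empty) followed by a weakly decreasing sequence of length $k$.

For $k\geq1$, comparing the two entries at the junction splits $\mathcal M_k$ into $\mathcal N_k$ and $\mathcal N_{k+1}$. For $k=0$ it splits into the empty sequence and $\mathcal N_1$.
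\end{proof}

\subsection{Specialization to a unitary lattice}

Fix $t>0$ and an integer $m\geq0$. Take $N$ large with $N\equiv m\pmod2$, and set
\begin{align}
\label{spec}
s=\frac{N-m}2,\qquad x_l=-y_l=l\delta,\qquad\delta=-\frac{4\ii ct}{N^2}.
\end{align}
The vertex $(i,j)$ is then $G((i-j)\delta)$. On the diagonal this is the identity. By \eqref{conj}, transposition replaces each weight by its complex conjugate.

Read the lattice from the bottom left to the top right, with the vertex $(i,j)$ acting on the sites $i+j-N-1$ and $i+j-N$. The incoming boundary is the state $\DW$. The triangle below the diagonal is a unitary circuit $U_N$, with layers $d=i-j=N-1,\dots,1$. The triangle above the diagonal is its adjoint.

By conservation of labels, the corner is empty exactly when all edges at its $s$ diagonal vertices have label $0$. These edges are the sites $j\leq-m$. Hence
\begin{align}
\label{Fprob}
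F(x;-x)=\|\Pi_mU_N\DW\|^2.
\end{align}

\begin{lem}
\label{lem:pos}
Under \eqref{spec} we have $R_k\geq0$ for all $k$, and
\begin{align}
\label{TNsq}
T_k^N=\sum_{\substack{n_1\geq\cdots\geq n_k\geq0\\0\leq\nu_1<\cdots<\nu_k}}\Bigg|\sum_{|I|=k}E_n(x_I)E_\nu(-x_I)\,\omega_x(I)\Bigg|^2.
\end{align}
\end{lem}

\begin{proof}
Recall that $Q(I,J)$ in \eqref{Q} is the partition function of the sorted L-shaped region. Cut this region along the diagonal, where the vertices are identities, and let $\tau$ record the labels there. The part above the diagonal depends only on $I$ and $\tau$; call its partition function $\Phi_I(\tau)$. The part below is the transpose of the same picture for $J$. Thus
\begin{align*}
Q(I,J)=\sum_\tau\Phi_I(\tau)\overline{\Phi_J(\tau)}.
\end{align*}
By \eqref{conj}, $E_n(y_J)=\overline{E_n(x_J)}$ and $f(y_j-y_l)=\overline{f(x_j-x_l)}$. For $k\geq1$ we obtain
\begin{align*}
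R_k=\sum_{n\in\mathcal N_k}\sum_\tau\Bigg|\sum_{|I|=\text{length}(n)}E_n(x_I)\prod_{i\in I,\,l\in I^c}f(x_i-x_l)\,\Phi_I(\tau)\Bigg|^2\geq0,
\end{align*}
while $R_0\geq0$ by \eqref{Fprob}.

Next, \eqref{remove} lets us delete or add any row $x_l$ together with the column $-x_l$. Using \eqref{cauchy},
\begin{align*}
z(x\setminus I;(-x)\setminus J)=z(x_J;-x_I)=\sum_{0\leq\nu_1<\cdots<\nu_k}E_\nu(x_J)E_\nu(-x_I).
\end{align*}
Substituting in \eqref{TN}, and using $\omega_y(J)=\overline{\omega_x(J)}$, gives \eqref{TNsq}.
\end{proof}

\subsection{Hamiltonian limit}

With $\xi_i=\xi(u_i)$, define
\begin{align}
\label{phidef}
\phi_\nu(\xi_1,\dots,\xi_k)=\frac{E_\nu(-u_1,\dots,-u_k)}{\prod_i\kappa(u_i)\prod_{i<j}f(u_i-u_j)}.
\end{align}
By \eqref{id1} and \eqref{id2} this is a rational function with real coefficients:
\begin{align}
\label{phi}
\phi_\nu=\prod_{i=1}^k\frac1{1-2\Delta\xi_i}\sum_{\sigma\in S_k}\prod_{i=1}^k\left(\frac{\xi_{\sigma(i)}}{2\Delta\xi_{\sigma(i)}-1}\right)^{\nu_i}\prod_{\substack{i<j\\\sigma(i)>\sigma(j)}}\left(-\frac{S(\xi_{\sigma(j)},\xi_{\sigma(i)})}{S(\xi_{\sigma(i)},\xi_{\sigma(j)})}\right).
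\end{align}
Let $T_0=1$. For $k\geq1$ define $T_k$ by \eqref{intro1}, with all contours equal to a small circle about the origin.

\begin{thm}
\label{thm:bonf}
For all $t>0$, $m\geq0$ and $K\geq0$,
\begin{align}
\label{bonf}
(-1)^K\Big(\PP(X(t)>-m)-\sum_{k<K}(-1)^kT_k\Big)\geq0.
\end{align}
Moreover, the series \eqref{intro1} converges to $\PP(X(t)>-m)$.
\end{thm}

\begin{proof}
By \eqref{tele} and Lemma \ref{lem:pos}, the inequality holds with $F(x;-x)$ and $T_k^N$ in place of the probability and $T_k$. By \eqref{Fprob} and Lemma \ref{lem:trotter}, $F(x;-x)\to\PP(X(t)>-m)$ as $N\to\infty$. It remains to show that $T_k^N\to T_k$ for fixed $k$.

Put $w_N(u)=\prod_{l\leq s}f(u-x_l)\prod_{l>s}\xi(u-x_l)$. The residue of $f$ at $0$ is $c$. So the inner sum in \eqref{TNsq} equals
\begin{align*}
\frac1{k!}\oint\frac{E_n(u)E_\nu(-u)}{\prod_{i\neq j}f(u_i-u_j)}\prod_{i=1}^kw_N(u_i)\frac{du_i}{2\pi\ii c},
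\end{align*}
taken over a small fixed contour that encloses all $x_l$. Repeated residues vanish because $1/f(0)=0$. The $k!$ terms of $E_n$ contribute equally, so we keep only the identity term. Changing variables by \eqref{id1}, we get
\begin{align*}
\oint\phi_\nu(\xi)\prod_{i=1}^k\xi_i^{n_i}w_N(u_i)\frac{d\xi_i}{2\pi\ii}.
\end{align*}
On the contour, $\xi(u-x_l)=\xi\exp(-x_l\eps(\xi)/c+O(N^{-2}))$. Also
\begin{align*}
\sum_{l>s}x_l-\sum_{l\leq s}x_l\to-\ii ct.
\end{align*}
Hence $w_N\to\xi^me^{\ii t\eps(\xi)}$ uniformly. The integrals decay geometrically in $n$ and $\nu$, uniformly in $N$, so $T_k^N\to T_k$.

For the last claim, take the circle so small that $|1-2\Delta\xi|\geq1/2$, that $|\xi/(2\Delta\xi-1)|\leq1/8$, and that each ratio of factors $S$ has modulus at most $2$. Since $\sum_i\nu_i\geq k(k-1)/2$, we find $T_k\leq C^kk!^2\,4^{-k(k-1)}$, where $C$ depends on $t$ and $m$. So $T_k\to0$, and \eqref{bonf} gives the convergence.
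\end{proof}

\section{Velocity of the leftmost particle}
\label{sec:vel}

From here on $\Delta>0$.

\subsection{Choice of contour}

Consider the region
\begin{align*}
\Omega=\{\xi:\ |\xi|\leq1,\ |\xi|<|1-2\Delta\xi|\}.
\end{align*}
For $\xi,\xi'\in\Omega$ we have $S(\xi,\xi')=(1-2\Delta\xi)+\xi\xi'\neq0$. So if $U\subset\Omega$ is compact, then $\phi_\nu$ is holomorphic near $U^k$. Moreover there are constants $C$ and $\theta<1$ with
\begin{align}
\label{geom}
|\phi_\nu|,\ |\nabla\phi_\nu|\leq C\theta^{\nu_1+\cdots+\nu_k}\qquad\text{on a fixed neighbourhood of }U^k.
\end{align}
Let $g(r)=2r\log(1/r)/(1-r^2)$. This function increases from $g(0)=0$ to $g(1)=1$. Define the threshold
\begin{align*}
v_\Delta=\max\{\sin p/g(r):\ r\leq1,\ re^{\ii p}\notin\Omega\}.
\end{align*}

\begin{lem}
\label{lem:thr}
If $\Delta\leq1/\sqrt2$, then $v_\Delta=\sqrt{1-\Delta^2}$. If $\Delta\geq1/\sqrt2$, then $v_\Delta\leq1/\sqrt2$.
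\end{lem}

\begin{proof}
For $\Delta=\cos\gamma$, the point $e^{\ii\gamma}$ is not in $\Omega$. This gives the lower bound.

For the upper bounds, put $D=\Delta^2$, $v^2=1-\min(D,\frac12)$ and $q=r^{-2}\geq1$. Suppose that $\sin p>vg(r)$. We must show that $\xi=re^{\ii p}\in\Omega$.

Since $g(r)\geq2r/(1+r^2)$, we have $\cos^2p<1-4v^2q/(1+q)^2$. Also
\begin{align*}
|\xi^{-1}-2\Delta|^2-1=q-1+4D-4\Delta\sqrt q\cos p.
\end{align*}
It is therefore enough to prove that
\begin{align*}
B:=(q-1+4D)^2-16Dq+\frac{64Dv^2q^2}{(1+q)^2}\geq0.
\end{align*}
If $D\leq\frac12$, then
\begin{align*}
B=(q-1)\left(q-1-8D+16D(1-D)\frac{3q+1}{(1+q)^2}\right)\geq(q-1)^2\left(1-\frac{8Dq}{(1+q)^2}\right)\geq0.
\end{align*}
If $D\geq\frac12$, then
\begin{align*}
\frac BD=\frac{(q-1)^2}D+16D-8(q+1)+\frac{32q^2}{(1+q)^2}.
\end{align*}
For $q\geq3$, the first two terms sum to at least $8(q-1)$ and the last term is at least $18$. For $q\leq3$, the expression increases with $D\geq\frac12$, so the previous case applies.
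\end{proof}

Given $v'\in(v_\Delta,1)$ and a small $r_0>0$, let
\begin{align*}
U=\{re^{\ii p}:\ r\leq1,\ v'g(r)\leq\sin p\}\cup\{|\xi|\leq r_0\}.
\end{align*}
This is a compact star-shaped subset of $\Omega$. Its boundary $\Gamma$ is piecewise smooth. It consists of the arc $\sin p\geq v'$ of the unit circle, together with a part inside the open disc on which $\sin p\leq v'g(r)$. Write $w(\xi)=\xi^me^{\ii t\eps(\xi)}$. Then $|w|=r^me^{t(1/r-r)\sin p}$, and so
\begin{align}
\label{wbound}
|w(\xi)|\leq|\xi|^{m-2v't}\qquad\text{on }\Gamma.
\end{align}
All contours in $T_k$ may be deformed to $\Gamma$.

\subsection{Fredholm determinant for the velocity}

Let $W_v=\{e^{\ii p}:\sin p>v\}$, with the measure $dp/2\pi$, and let
\begin{align*}
K(\xi,\xi')=\frac{-\xi\,S(\xi',\xi')}{S(\xi,\xi')\,\big(2\Delta S(\xi,\xi')+\xi-\xi'\big)}.
\end{align*}
For $v>v_\Delta$, the closure of $W_v$ lies in $\Omega$, and $K$ is continuous there. Indeed, on the unit circle the second factor of the denominator equals $-\xi'\big((1-2\Delta\xi)(1-2\Delta\bar\xi')-\xi\bar\xi'\big)$, which cannot vanish in $\Omega$. On the diagonal,
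\begin{align*}
K(e^{\ii p},e^{\ii p})=\frac1{4\Delta(\Delta-\cos p)}.
\end{align*}

\begin{thm}
\label{thm:vel}
For every $\Delta>0$ and $v_\Delta<v\leq1$,
\begin{align*}
\lim_{t\to\infty}\PP(X(t)>-2vt)=\det(1-K)_{L^2(W_v)}.
\end{align*}
\end{thm}

\begin{proof}
Take $m=\lceil2vt\rceil$ and $v'\in(v_\Delta,v)$, and fix $k$ and $\nu$. By \eqref{wbound}, $|w|\leq1$ on $\Gamma$, and $w\to0$ at every point of $\Gamma$ inside the disc.

Consider the part of $\Gamma^k$ where some variable lies inside the disc. On this part $\phi_\nu\prod_iw(\xi_i)$ tends to zero in $L^2$. By Lemma \ref{lem:free}(i), its contribution to the integrals in \eqref{intro1} tends to zero in $\ell^2$, as a function of $n$.

The remaining part lies on the torus, and Lemma \ref{lem:free}(ii) applies to it. The indices $(n_i+m)/2t$ range over a region that converges to $\{\rho_1\geq\cdots\geq\rho_k\geq v\}$. The limiting measure does not charge the boundary of this region. Hence
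\begin{align*}
\lim_{t\to\infty}\sum_{n_1\geq\cdots\geq n_k\geq0}\left|\oint\phi_\nu\prod_{i=1}^k\xi_i^{n_i}w(\xi_i)\frac{d\xi_i}{2\pi\ii}\right|^2=\int_{\sin p_1>\cdots>\sin p_k>v}|\phi_\nu(e^{\ii p})|^2\frac{d^kp}{(2\pi)^k}.
\end{align*}
By \eqref{geom} and Lemma \ref{lem:free}(i), we may sum over $\nu$ by dominated convergence. Lemma \ref{lem:det} below shows that $\sum_\nu|\phi_\nu|^2=\det(K(\xi_i,\xi_j))$, which is symmetric. Therefore
\begin{align*}
\lim_{t\to\infty}T_k=\frac1{k!}\int_{W_v^k}\det_{1\leq i,j\leq k}\big(K(\xi_i,\xi_j)\big)\frac{d^kp}{(2\pi)^k}.
\end{align*}
These limits, taken with alternating signs, form the Fredholm series of $\det(1-K)$. That series converges by Hadamard's inequality. Now let $t\to\infty$ in \eqref{bonf}, and then let the truncation order tend to infinity through even and through odd values.
\end{proof}

\subsection{Determinant evaluation of the limit}

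\begin{lem}
\label{lem:det}
If $\xi_1,\dots,\xi_k\in\Omega$ have modulus $1$, then
\begin{align}
\label{det}
\sum_{0\leq\nu_1<\cdots<\nu_k}|\phi_\nu(\xi)|^2=\det_{1\leq i,j\leq k}\left(\frac{-c^2\,\xi_i}{\kappa(u_i)^2[u_j-u_i+\eta][u_j-u_i+2\eta]}\right)=\det_{1\leq i,j\leq k}\big(K(\xi_i,\xi_j)\big).
\end{align}
\end{lem}

\begin{proof}
We have $\overline{\phi_\nu(\xi)}=\phi_\nu(\xi_1^{-1},\dots,\xi_k^{-1})$, and $\xi_i^{-1}$ has rapidity $-u_i-\eta$. Since $\xi_i$ and $\bar\xi_i$ lie in $\Omega$, \eqref{id2} gives $|\xi(-u_i)|<1$ and $|\xi(u_i+\eta)|<1$. So \eqref{phidef} and \eqref{cauchy} show that the sum equals
\begin{align*}
\frac{z(-u_1,\dots,-u_k;\,u_1+\eta,\dots,u_k+\eta)}{\prod_i\kappa(u_i)\kappa(-u_i-\eta)\prod_{i\neq j}f(u_i-u_j)}.
\end{align*}
In Izergin's formula \eqref{izergin} for the numerator, the prefactor is $c^k\prod_{i\neq j}f(u_i-u_j)$. Together with $\kappa(u)\kappa(-u-\eta)=-\kappa^2/\xi$, this gives the first equality.

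The second equality holds entry by entry. It follows from \eqref{id1}, the relation $2\Delta[d+\eta]-[d]=[d+2\eta]$, and $S(\xi,\xi)=\kappa^2$.
\end{proof}

\subsection{Specialization to $\Delta\leq1/\sqrt2$}

\begin{cor}
\label{cor:full}
Let $0<\Delta=\cos\gamma\leq1/\sqrt2$. Then $-X(t)/2t$ converges in distribution to a random variable $V\in(\sin\gamma,1)$. Its distribution function is continuous, and is given by \eqref{intro3}.
\end{cor}

\begin{proof}
By Lemma \ref{lem:thr}, Theorem \ref{thm:vel} applies for $\sin\gamma<v\leq1$. The arc $\cos p<\Delta$ is parametrized by $u=\lambda-\ii\gamma/2$ with $\lambda\in\mathbb R$. On this arc,
\begin{align*}
\sin p=-\frac{\sin\gamma\,\sinh2\lambda}{\cosh2\lambda-\cos\gamma},\qquad\frac{\xi\,dp}{\kappa^2}=\frac{d\lambda}{\ii c}.
\end{align*}
Solving a quadratic equation for $e^{-2\lambda}$ shows that $W_v$ is an interval of length $\ell$, where $\tanh\ell=\tan\gamma\,\sqrt{1-v^2}/v$. The first determinant in \eqref{det} turns the kernel into the convolution kernel $\mathcal K$. This proves \eqref{intro3} for $\sin\gamma<v\leq1$. The determinant is continuous in $v$ and equals $1$ at $v=1$.

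It remains to show that the determinant tends to $0$ as $v\downarrow\sin\gamma$, that is, as $\ell\to\infty$. Shifting the contour by $-\ii\pi$, we find
\begin{align*}
\int_{\mathbb R}\mathcal K(0,\lambda)e^{-\ii\omega\lambda}d\lambda=\frac{e^{-\gamma\omega}-e^{-2\gamma\omega}}{1-e^{-\pi\omega}}.
\end{align*}
This lies in $[0,1]$ because $2\gamma<\pi$. Thus $0\leq\mathcal K\leq1$ as an operator, and
\begin{align*}
0\leq\det(1-\mathcal K)_{L^2(0,\ell)}\leq e^{-\operatorname{Tr}\mathcal K}=e^{-\ell/(2\pi\sin2\gamma)}\to0.
\end{align*}
The cases $v\leq\sin\gamma$ and $v>1$ follow by monotonicity in $v$.
\end{proof}

\begin{rmk}{\rm
For every $\Delta>0$, the first term of the Fredholm series gives
\begin{align*}
1-\det(1-K)_{L^2(W_v)}\sim\frac{\sqrt{1-v^2}}{4\pi\Delta^2}\qquad\text{as }v\uparrow1.
\end{align*}
So the fluctuations of $X(t)$ are of order $t$, however weak the interaction. At $\Delta=0$, Theorem \ref{thm:bonf} still holds, but $\Omega$ does not meet the unit circle and the argument of this section does not apply.
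}\end{rmk}

\begin{rmk}{\rm
For $\Delta>1/\sqrt2$, the range $v\leq v_\Delta$ remains open. We expect bound states of magnons to contribute there. The range shrinks as the anisotropy grows. For $\Delta>1$, points outside $\Omega$ satisfy $\sin p\leq1/2\Delta$ and $r\geq1/(2\Delta+1)$, so $v_\Delta=O(1/\log\Delta)$.
}\end{rmk}

\section{Edge of the light cone}
\label{sec:edge}

In this section we return to the scale on which the free chain has Tracy--Widom fluctuations. Only the terms $T_1$ and $T_2$ are needed.

\begin{thm}
\label{thm:edge}
The limit \eqref{intro4} holds for every $\Delta>0$ and $a\in\mathbb R$.
\end{thm}

\begin{proof}
Take $m=\lceil2t+at^{1/3}\rceil$. By \eqref{bonf},
\begin{align}
\label{sandwich}
T_1-T_2\leq\PP(X(t)\leq-m)\leq T_1.
\end{align}
Fix $v'\in(v_\Delta,1)$, and write $\xi=re^{\ii(\pi/2+\vartheta)}$ with $|\vartheta|\leq\pi$. Deform the contours to the boundary $\Gamma'$ of $U\cap\{r\leq e^{-|\vartheta|}\}$. This curve meets the unit circle only at $\xi=\ii$.

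Where $r=e^{-|\vartheta|}$, there is a constant $c_0>0$ such that
\begin{align*}
|w|=\exp\big(-m|\vartheta|+2t\sinh|\vartheta|\cos\vartheta\big)\leq\exp\big(-c_0t|\vartheta|^3+|a|t^{1/3}|\vartheta|\big).
\end{align*}
Here we used that $\vartheta-\sinh\vartheta\cos\vartheta$ is positive on $(0,\pi]$ and is asymptotic to $\vartheta^3/3$ at $0$. On the rest of $\Gamma'$, $w$ is exponentially small in $t$ by \eqref{wbound}. Consequently
\begin{align*}
\|w\|^2_{L^2(\Gamma')}=O(t^{-1/3}),\qquad\|(\xi-\ii)w\|^2_{L^2(\Gamma')}=O(t^{-1}).
\end{align*}
By \eqref{geom} and Lemma \ref{lem:free}(i), the first estimate gives $T_2=O(t^{-2/3})$. The second shows that replacing $\phi_\nu(\xi)$ by $\phi_\nu(\ii)$ changes $T_1^{1/2}$ by $O(t^{-1/2})$.

Now $\sum_\nu|\phi_\nu(\ii)|^2=K(\ii,\ii)=1/4\Delta^2$. Also $\oint\xi^ne^{\ii t\eps(\xi)}d\xi/2\pi\ii$ has modulus $|J_{n+1}(2t)|$, where $J$ is the Bessel function. Therefore
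\begin{align*}
T_1^{1/2}=\Big(\frac1{4\Delta^2}\sum_{n>m}J_n(2t)^2\Big)^{1/2}+O(t^{-1/2}).
\end{align*}
The classical edge asymptotics of Bessel functions \cite[Section 4]{boo} give
\begin{align*}
t^{1/3}\sum_{n>m}J_n(2t)^2\to\int_a^\infty\mathrm{Ai}(y)^2dy.
\end{align*}
The theorem now follows from \eqref{sandwich}.
\end{proof}

\appendix

\section{Convergence of the unitary circuit}
\label{app:trotter}

A configuration reached from $\DW$ by $j$ hops corresponds to a partition of size at most $j$. If the partition has $r$ distinct parts, then $r(r+1)/2\leq j$, and exactly $2r+1$ bonds have unequal labels. So at most $3\sqrt{j+1}$ of the operators $h_{i,i+1}$ act non-trivially on the configuration.

Hence $\|H^n\psi\|\leq C_\psi^n\sqrt{n!}$ for every basis vector $\psi$. By Nelson's analytic vector theorem, $H$ is essentially self-adjoint, and $e^{-\ii tH}\DW$ is given by the exponential series.

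\begin{lem}
\label{lem:trotter}
Under \eqref{spec}, $U_N\DW\to e^{-\ii tH}\DW$ in norm as $N\to\infty$.
\end{lem}

\begin{proof}
Layer $d$ applies $G(d\delta)$ to every second bond, and the parity alternates with $d$. We may extend each layer to the whole chain, because the added gates meet only the labels $00$ or $11$.

Write each gate as $1+(G-1)$, and expand the product. The operator $G(d\delta)-1$ annihilates $\ket{00}$ and $\ket{11}$, and has entries $O(d|\delta|)$. Consider the terms with $r_d$ such factors from layer $d$, and put $n=\sum_dr_d$. Gates in one layer commute. By the count of bonds above, these terms have total $\ell^1$ norm at most
\begin{align*}
C^n\sqrt{n!}\,\prod_d\frac{(d|\delta|)^{r_d}}{r_d!}.
\end{align*}
Since $\sum_dd|\delta|$ is bounded, all terms of order $n$ together have norm at most $C_1^n/\sqrt{n!}$, uniformly in $N$.

It therefore suffices to treat each $n$ separately. Terms with two factors in one layer contribute $O(1/N)$. In the others, we may replace $G(d\delta)-1$ by $d\delta\,h/c$. The numbers $d\delta/c$ vary slowly with $d$, and their sum over each parity class tends to $-\ii t$. So the order $n$ term is a Riemann sum converging to $(-\ii tH)^n\DW/n!$.
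\end{proof}

\section{Free evolution on contours}
\label{app:free}

\begin{lem}
\label{lem:free}
{\rm(i)} Let $\Gamma$ be a finite union of compact smooth arcs in the closed unit disc. Then the map
\begin{align*}
\psi\mapsto\left(\int_{\Gamma^k}\psi(\xi)\prod_{i=1}^k\xi_i^{n_i}\frac{d\xi_i}{2\pi\ii}\right)_{n_1,\dots,n_k\geq0}
\end{align*}
is bounded from $L^2(\Gamma^k)$ to $\ell^2$.

{\rm(ii)} Let $\psi$ be square integrable on the torus $|\xi_1|=\cdots=|\xi_k|=1$. For $n\in\mathbb Z^k$ put
\begin{align*}
\alpha_t(n)=\oint\psi(\xi)\prod_{i=1}^k\xi_i^{n_i}e^{\ii t\eps(\xi_i)}\frac{d\xi_i}{2\pi\ii}.
\end{align*}
As $t\to\infty$, the measure with mass $|\alpha_t(n)|^2$ at each point $n/2t$ converges weakly. Its limit is the image of $|\psi(e^{\ii p})|^2d^kp/(2\pi)^k$ under the map $p\mapsto(\sin p_1,\dots,\sin p_k)$.
\end{lem}

\begin{proof}
(i) The length of $\Gamma$ inside any disc of radius $\rho$ is $O(\rho)$. By Carleson's embedding theorem \cite{car}, this implies
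\begin{align*}
\Big\|\sum_{n\geq0}a_n\xi^n\Big\|_{L^2(\Gamma)}\leq C\|a\|_{\ell^2}.
\end{align*}
The case $k=1$ follows by duality, and the general case by taking tensor powers.

(ii) Put $\Psi_t(p)=\psi(e^{\ii p})\prod_ie^{\ii p_i}e^{2\ii t(\cos p_i-\Delta)}$. For $\zeta\in\mathbb R^k$, Parseval's identity gives
\begin{align*}
\sum_n|\alpha_t(n)|^2e^{\ii\zeta\cdot n/2t}=\int\Psi_t(p-\zeta/2t)\overline{\Psi_t(p)}\frac{d^kp}{(2\pi)^k}\to\int|\psi(e^{\ii p})|^2e^{\ii\sum_i\zeta_i\sin p_i}\frac{d^kp}{(2\pi)^k}.
\end{align*}
The limit uses the continuity of translations in $L^2$. L\'evy's continuity theorem completes the proof.
\end{proof}

\end{document}
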